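\documentclass[11pt]{article}

\usepackage{cite}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}

\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\err}{\operatorname{err}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\claim}[1]{\par\medskip\noindent{\bf Claim #1:}}
\newcommand{\claimproof}[1]{\par\smallskip\noindent Proof of Claim #1:}

\title{A proof of Chv\'atal's toughness conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph $G$ is $t$-tough if $|S|\ge t\,c(G-S)$ whenever the number $c(G-S)$ of components of $G-S$ is at least two. Every Hamiltonian graph is $1$-tough. In 1973, Chv\'atal conjectured that there is a constant $t_0$ such that every $t_0$-tough graph on at least three vertices is Hamiltonian. It was shown recently that constant toughness forces a cycle of polynomial length, and that polylogarithmic toughness forces an almost spanning cycle. We prove Chv\'atal's conjecture.
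\end{abstract}

\section{The conjecture}
Write $c(G)$ for the number of components of a graph $G$. We call $G$ {\bf $t$-tough} if $|S|\ge t\,c(G-S)$ for every $S\subset V(G)$ with $c(G-S)>1$. The {\bf toughness} $t(G)$ is the largest such $t$, and is infinite for complete graphs. Chv\'atal~\cite{Chva73} introduced this parameter in order to study Hamilton cycles. He observed that Hamiltonian graphs are $1$-tough and proposed the following converse.

\begin{conjecture}[Chv\'atal~\cite{Chva73}]\label{conj}
There is a constant $t_0$ such that every $t_0$-tough graph on at least three vertices is Hamiltonian.
\end{conjecture}

Large toughness can often be read from the spectrum. Let $G$ be a connected $d$-regular graph with second largest absolute eigenvalue $\lambda$. After work of Alon~\cite{Alon95} and Brouwer~\cite{Brou95}, Gu~\cite{Gu21} proved Brouwer's conjecture that $t(G)\ge d/\lambda-1$. Greaves and Zhu~\cite{GrZh26} then proved Haemers' extension to irregular graphs. Conjecture~\ref{conj} would turn all such bounds into conditions for Hamiltonicity. In particular, it contains the Krivelevich--Sudakov conjecture that a large constant ratio $d/\lambda$ forces a Hamilton cycle, which was proved by Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS}.

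Bauer, Broersma and Veldman~\cite{BaBV00} showed that $t_0$ cannot be less than $9/4$. The conjecture is known for various classes, among them chordal graphs (see~\cite{KaKa17}) and dense almost regular graphs~\cite{Shan26}, and its fractional relaxation is true~\cite{Wang26}. The older literature is surveyed in~\cite{BaBS06}. For general graphs on $n$ vertices, Segal and Verstraete~\cite{SeVe26} recently proved that toughness $15$ gives a cycle of length $\Omega(n^{1/20})$. Christoph, Hunter and Sudakov~\cite{ChHS26} proved that toughness polylogarithmic in $n$ gives an almost spanning cycle.

We prove the conjecture in full. Our constant is very large, and we do not compute it.

\begin{theorem}\label{main}
There is a constant $t_0$ such that every graph $G$ on at least three vertices with $t(G)\ge t_0$ has a Hamilton cycle.
\end{theorem}

\section{The proof}
A {\bf router} in $G$ is a pair $(W,T)$, where $T\subseteq W\subseteq V(G)$ and $|T|$ is even and positive, with the following property. For every perfect matching $M$ on $T$, regarded as a set of new edges, $G[W]+M$ has a Hamilton cycle containing $M$. The vertices of $T$ are the {\bf terminals}. If we attach a pendant path at a terminal and make its other end a terminal instead, we again have a router.

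This is an undirected form of the Hamilton routers of Bowtell, Montgomery, M\"uyesser and Pokrovskiy~\cite{BMMP26}. M\"uyesser~\cite{Muye26} used them in expanders of polylogarithmic degree. Our main tool is a router whose terminals have a density that does not depend on the order of the graph.

\begin{theorem}\label{router}
For every $\alpha>0$ there is $c>0$ such that the following holds for all large $d$. Every graph with maximum degree at most $d$ and average degree at least $\alpha d$ has a subgraph $H$ containing a router $(W,T)$ such that every vertex of $H$ has, in $H$, at least $d^{1-o(1)}$ neighbours in $T$ and at least $cd$ neighbours outside $W$.
\end{theorem}

Throughout, $o(1)$ refers to $d\to\infty$ and is uniform in the number of vertices. The letters $c$ and $C$ denote positive constants that may change from line to line. We use freely the theorems of Hall and Tutte, the max-flow min-cut theorem and the matroid intersection theorem.

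\subsection{The tools}
We begin with a form of the local lemma, proved by the counting argument of Rosenfeld~\cite{Rose20}. Let $0<\eta\le1$, and let $\omega_i$ be finitely many independent random objects. Some pairs of outcomes of distinct objects are said to {\bf conflict}. A {\bf test} is a sum $f=\sum_i f_i(\omega_i)$ with $0\le f_i\le1$, together with numbers $h_f\ge0$ and $\eta_f\in[\eta,1]$. An outcome {\bf passes} the test if
$$f\le(1+\eta_f)^2\,\E f+h_f/\eta_f .$$

\begin{lemma}\label{select}
Some outcome has no conflict and passes all tests, provided that for every $i$,
\begin{equation}\label{load}
\sum_{j\ne i}\Pr(\omega_i\text{ and }\omega_j\text{ conflict})+\sum_{f:\,f_i\not\equiv0}e^{-h_f}\le\frac\eta4 .
\end{equation}
\end{lemma}
\begin{proof}
Call an index set $I$ valid if its objects have no conflict and every partial sum $\sum_{j\in I}f_j$ is at most the threshold of $f$. Let $z(I)$ be the probability of this event. We show by induction on $|I|$ that $z(I-i)\le(1+\eta)z(I)$ for $i\in I$.

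Condition on $I-i$ being valid. For $J\subseteq I$ and nonnegative functions $u_j(\omega_j)$, the inductive hypothesis bounds the conditional mean of $\prod_{j\in J}u_j$ by $\prod_{j\in J}(1+\eta)\E u_j$. So the probability of each conflict involving $i$ at most doubles, since $\omega_i$ is unaffected by the conditioning. Also, the conditional mean of $\exp(\eta_f\sum_{j\in I}f_j)$ is at most
$$\prod_j\left(1+(1+\eta)\E(e^{\eta_ff_j}-1)\right)\le\exp\left(\eta_f(1+\eta_f)^2\E f\right),$$
so the threshold of $f$ is exceeded with probability at most $e^{-h_f}$. By (\ref{load}), $I$ is invalid with conditional probability at most $\eta/2\le\eta/(1+\eta)$.
\end{proof}

The next lemma lets us control all vertex sets at once. The reduction to connected sets in its proof is as in Bilu and Linial~\cite{BiLi06}.

Let $K$ be a stochastic matrix indexed by $V$ with entries at most $\beta^3$, and put $f_S=K1_S$. Suppose that $\omega_i$ determines a measure $\theta_i$ on $V\times V$ of mass at most one, and put $\theta=\sum_i\theta_i$. Let $V_i$ be a fixed set supporting $K(x,\cdot)$ and $K(y,\cdot)$ whenever $\theta_i(x,y)$ can be positive. Call two vertices {\bf related} if they lie in a common $V_i$. Suppose that each vertex is related to at most $N$ vertices, where $N\ge10$. Let $\phi(a,b)$ be either $ab$ or $a+b-2ab$, and put $\Phi(u,w)=\int\phi(u(x),w(y))\,d\theta$.

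\begin{lemma}\label{allsets}
Let $\eta'\in[\eta,1]$. There is a family of tests, contributing at most $1/N$ to (\ref{load}), such that an outcome passing them satisfies, for all $S,S'\subseteq V$,
$$\Phi(f_S,f_{S'})\le(1+\eta')^2\E\Phi(f_S,f_{S'})+C\beta\int\big(f_S(x)+f_{S'}(y)\big)\,d(\theta+\E\theta)+\frac{C\beta\log N}{\eta'}(|S|+|S'|).$$
\end{lemma}
\begin{proof}
Put $u_R=\min\{1,\beta^{-1}K1_R\}$. Take the test $\Phi(u_R,u_{R'})$, with parameters $6|R\cup R'|\log N$ and $\eta'$, whenever $R\cup R'$ is nonempty and connected in the graph of related pairs. At most $N^{4j}$ such pairs with $|R\cup R'|=j$ meet a given $V_i$. This gives the bound $1/N$. Since $\Phi(u_R,u_{R'})$ is additive over the components of $R\cup R'$, the resulting inequality holds for all pairs $R,R'$.

Now choose $R\subseteq S$ and $R'\subseteq S'$ independently, keeping each vertex with probability $\beta$. The variable $Y=\beta^{-1}K1_R(x)$ has mean $f=f_S(x)$ and variance at most $\beta^2f$. Hence $\E(Y-1)^+$ is at most $\beta\sqrt f$, and is at most $\beta^2f$ if $f\le1/2$. So the mean of $u_R(x)$ is within $2\beta f$ of $f$. Since $\phi$ is affine and $1$-Lipschitz in each variable, averaging over $R,R'$ proves the lemma.
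\end{proof}

We use sublinear expanders, following Koml\'os and Szemer\'edi~\cite{KoSz94}. A graph with $n\ge2$ vertices and maximum degree at most $d$ is a {\bf $(\gamma,d)$-expander} if $e(S,\overline S)\ge\gamma d|S|/\log_2^2(8|S|)$ whenever $1\le|S|\le n/2$. To find one we use the function $g(s)=s(1-1/\log_2(4s))$, with $g(0)=0$. It satisfies $g(s)-g(s-1)\ge1/2$ and
\begin{equation}\label{gap}
g(s)-g(a)-g(b)\ge a/\log_2^2(8a)\qquad(1\le a\le b,\ a+b\le s).
\end{equation}

Let $P$ be the simple random walk on a $(\gamma,d)$-expander, with stationary distribution $\bar\pi$, and let $\tilde P=(I+P)/2$. Let $\varphi(u)$ be the least conductance, for $\tilde P$, of a set of measure at most $\min\{u,1/2\}$. Morris and Peres~\cite{MoPe05} proved that $|\tilde P^i(x,y)/\bar\pi(y)-1|\le\xi$ whenever $i\ge1+\int_{4\min\bar\pi}^{4/\xi}4u^{-1}\varphi(u)^{-2}\,du$. Here $\varphi(u)\ge c/\log^2(Cun)$, and so
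$$|\tilde P^i(x,y)-\bar\pi(y)|\le C\exp(-ci^{1/5}),$$
with constants depending only on $\gamma$. Summing over $i$ shows that all effective resistances are at most $C$. If the graph is bipartite, then its spectrum is symmetric. Comparing $x^i$ with $((1+x)/2)^i$ for $0\le x<1$ and using the Cauchy--Schwarz inequality, we then get
\begin{equation}\label{mix}
\left|\tfrac12(P^i+P^{i+1})(x,y)-\bar\pi(y)\right|\le C\exp(-ci^{1/5}).
\end{equation}

\begin{theorem}[Easo, Severo and Tassion~\cite{EaST25}]\label{cutsets}
Suppose that in an infinite connected locally finite graph, the effective resistances from the vertices to infinity are bounded. Then there is $C$ such that, for every vertex $v$ and every $s$, at most $C^s$ minimal edge sets of size $s$ separate $v$ from infinity.
\end{theorem}

Recall that a {\bf bond} is a minimal nonempty edge cut. Fix $\gamma$ and $d$, and attach a copy of every $(\gamma,d)$-expander at its own vertex of the infinite cubic tree. Theorem~\ref{cutsets} applies to this graph. It follows that in a $(\gamma,d)$-expander, each edge lies in at most $C(\gamma,d)^s$ bonds of size $s$.

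Call $A\subseteq E(N)$ {\bf shattered} if every subset of $A$ is the intersection of $A$ with a perfect matching of $N$. A shattered set is a matching. From now on, $D=2^{32}$.

\begin{lemma}\label{shatter}
Every bipartite multigraph with $n\ge1$ vertices, maximum degree at most $D$ and at least $Dn/4$ edges has a subgraph $N$ with a nonempty shattered set $A$ such that every vertex of $N$ is within distance $C$ of $A$ in $N$. Here $C$ is an absolute constant.
\end{lemma}
\begin{proof}
Two parallel edges would serve as $N$, so assume that the graph is simple. Let $k=\lceil n/16\rceil$. A greedy count gives at least $(Dk)^k/k!\ge4^n$ matchings of size $k$. So some subgraph has at least $2^n$ perfect matchings. Write $\operatorname{pm}(N)$ for the number of perfect matchings of $N$. Choose a subgraph $N$ with at least one edge that maximizes $\gamma=\log_2\operatorname{pm}(N)/g(e(N))$. Then $\gamma\ge1/D$.

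Let $x_e$ be the proportion of perfect matchings of $N$ that contain $e$. Comparing $N$ with $N-e$ gives $x_e\ge c_1:=1-2^{-1/(2D)}$. Suppose that a cut has $s$ edges and that its sides span $a\le b$ edges. Fixing the matching edges in the cut shows that $\operatorname{pm}(N)\le2^{s+\gamma g(a)+\gamma g(b)}$. The first side has at most $2a+s$ vertices. By (\ref{gap}), $N$ is a $(c,D)$-expander. In particular $N$ is connected, and so $x_e<1$ for all $e$.

Suppose that a set $A$ is not shattered. Then some $y\in\{0,1\}^A$ does not extend to a fractional perfect matching. Orient $N$ from one side to the other. There is no circulation equal to $y_e-x_e$ on $A$ and at least $-x_e$ elsewhere. By Hoffman's circulation theorem, some cut is violated: the lower bounds on its entering edges have a larger sum than the upper bounds on its leaving edges. Every cut is a disjoint union of consistently oriented bonds, so some bond is violated.

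Let this bond have $s$ edges, $j$ of them in $A$. The violation gives $j>c_1(s-j)$. Also $j\ge2$, because every single edge is shattered. Thus $j\ge j_s:=\max\{2,\lceil c_1s/2\rceil\}$.

Let $r$ be a large constant. If $e(N)<r$, take any one edge as $A$. Otherwise choose a maximal set of vertices at pairwise distances greater than $2r$, and at each of them take a connected subgraph with $r$ edges. Form $A$ by picking a random edge from each of these disjoint subgraphs. A bad event is that $j_s$ specified edges of a bond of size $s$ are all picked. Give it weight $(2/r)^{j_s}$. The bad events involving one subgraph have total weight at most $r\sum_s(2C)^s(2/r)^{j_s}\le1/4$. By the local lemma, they can all be avoided.
\end{proof}

\subsection{The routers}
We start with a very sparse router and increase the density of its terminals by a constant factor in each of many rounds. A shattered edge will allow us to exchange one terminal for two. Most of the work goes into finding the necessary paths without ever blocking the later ones.

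\begin{proof}[\bf Proof of Theorem~\ref{router}]
Take a bipartite subgraph with at least half of the edges, and in it a subgraph $H$ maximizing $e(H)/g(|V(H)|)$. By (\ref{gap}), $H$ is a $(c,d)$-expander. In particular its degrees lie between $cd$ and $d$. Let $V=V(H)$ and $n=|V|$. Let $P$ be the simple random walk on $H$, and put $\pi(v)=\deg(v)/d$ and $\partial S=e(S,\overline S)/d$. Reversibility gives $P^i(x,y)\le CP^i(y,x)$.

Give every edge of $H$ the length $\kappa=\log(d+1)$. Distances in $H$ refer to these lengths, and $\B(X,r)$ is the set of vertices within distance $r$ of $X$. Then $|\B(x,r)|\le e^r$, and
\begin{equation}\label{near}
y\in\B(x,r)\quad\Longrightarrow\quad P^j(x,y)\ge e^{-r}\ \text{ for some }j\le r.
\end{equation}
The quantity $p_i=\max_{x,y}P^i(x,y)$ is nonincreasing, and $p_1\le C/d$. Together with (\ref{mix}), this gives
\begin{equation}\label{heat}
p_i\le\exp(-(\kappa i)^{1/7})+C/n\qquad(i\ge1).
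\end{equation}

Each round has a parameter $L$. Initially $L=\frac1{20}\log n$. It decreases by a small constant $c_0$ from one round to the next, and the last round is the first one with $L<2\sqrt\kappa$. Put
$$\rho=e^{-L},\quad m=\lceil L^9\rceil,\quad K=\tfrac12(P^m+P^{m+1}),\quad r_1=\sqrt L,\quad r_{j+1}=r_j^{1/11}\ \ (j=1,2,3).$$
Note that $\kappa\le L^2$ and $p_m\le\rho^{10}$. We write $\Lambda$ for a quantity of the form $\exp((\log L)^C)$, we write $\epsilon$ for one of the form $\exp(-L^c)$, and we put
$$\err(S)=\Lambda\rho\,\partial S+\epsilon\rho|S|.$$
The exponents $C$ and $c$ may change from line to line, but they do not depend on the round. Statements involving $S$ are made for all $S\subseteq V$.

Let $f_S=K1_S$, and write $f_S(A)=\sum_{a\in A}f_S(a)$. Put
$$\phi_S(x,y)=f_S(x)+f_S(y)-2f_S(x)f_S(y).$$
This is the probability that independent $K$-steps from $x$ and $y$ end on different sides of $S$. So $\phi_S$ satisfies the triangle inequality, and $\phi_S(x,y)\ge|f_S(x)-f_S(y)|$. A measure $\nu$ on $V$ is {\bf good} if
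$$\nu P^i\le\Lambda(\rho+p_i)\ \text{ pointwise}\quad(1\le i\le m),\qquad
\sum_{x,y}\nu(x)P^i(x,y)\phi_S(x,y)\le\err(S)\quad(0\le i\le m).$$
A set is good if its indicator is good. Each step of a walk started from the measure $\pi$ crosses the boundary of $S$ with weight $2\partial S$, so $\rho\pi$ is good. If $\nu$ is good, then $\nu P^m\le\Lambda\rho\pi$. By the triangle inequality, both conditions then hold for all $i\le\Lambda$, and $\Lambda\sum_{i\le\Lambda}\nu P^i$ is good.

A family of vertex sets $Q_j$ is {\bf tame} if $\sum_j1_{Q_j}$ is good and
$$\sum_j\sum_{x,y\in Q_j}\phi_S(x,y)\le\err(S).$$
Thus moving vertices of a set $A$ within the sets $Q_j$ changes $f_S(A)$ by at most $\err(S)$.

\claim{1} Let $x_0\cdots x_k$ be a walk, and put $\tau_i=(\log(2(i+1)^2))^{10^4}$. There is a path from $x_0$ to $x_k$ with at most $2(k+1)^2$ vertices, each within distance $\tau_i$ of some $x_i$, which has at most $\psi(r)=(2r+1)\exp(2r^{1/10^4})$ vertices in every ball of radius $r$.

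\claimproof{1} Give $v$ the weight $w(v)=\min_i(i+1)^{-2}\exp(\dist(v,x_i)^{1/10^4})$, and take a path of least total weight. This total is less than $2$, as the walk shows. The first two assertions follow. In $\B(v,r)$, all weights are within a factor $\exp(r^{1/10^4})$ of $w(v)$. For the last assertion, compare the subpath between the first and last visits to this ball with a shortest route through $v$.

\medskip
We call this path the {\bf straightening} of the walk. We assign to each of its vertices a {\bf time} $i$ as in Claim 1, giving the ends times $0$ and $k$. Only $x_0$ can have time $0$.

\claim{2} Let $\omega_j$ be independent random walks, not necessarily Markovian, each of which is empty or starts at a fixed vertex. Suppose that each consists of at most $\Lambda$ {\bf legs}, that is, walks with at most $m+1$ edges traversed in either direction. Suppose that for a good measure $\nu$, the expected total number of occurrences of each leg $x_0\cdots x_k$ is at most $\nu(x_0)\prod_iP(x_{i-1},x_i)$. Then there are tests, contributing at most $\rho^2$ to (\ref{load}), that force the straightenings $Q_j$ to form a tame family.

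\claimproof{2} We have $|Q_j|\le\Lambda$, and every vertex of $Q_j$ is within distance $(\log L)^C$ of a leg. By (\ref{near}), the expected number of legs that start at $x$ and come this close to $y$ is at most $\Lambda\sum_{i\le\Lambda}\nu(x)P^i(x,y)$. With the triangle inequality, this shows that all the conditions for tameness hold in expectation.

For the pointwise condition, use the tests $\sum_j\sum_{x\in Q_j}P^i(x,v)/(\Lambda(\rho+p_i))$ with $\eta_f=1$. Each object affects at most $e^\Lambda$ of them, so $h_f=\Lambda$ suffices. For the other two conditions, apply Lemma~\ref{allsets} with $\phi(a,b)=a+b-2ab$, $\beta=\rho^2$, $\eta'=1$, $N=e^\Lambda$ and
$$\theta_j(x,y)=\Lambda^{-1}1_{Q_j}(x)\Big(1_{Q_j}(y)+\sum_{i=0}^mP^i(x,y)\Big).$$
By the pointwise condition, its error terms are at most $\Lambda\rho^2|S|$. This proves Claim 2.

\medskip
We now describe the rules of the construction. We place paths, called {\bf pieces}, in a sequence of steps, with at most $\Lambda$ steps per round. Every piece is a straightening, and the pieces of one step form a tame family. We write $U$ for the set of vertices of all pieces placed so far.

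Some vertices of $U$ are {\bf tips}, until we retire them. Tips are more than $r_1$ apart, and each is more than $r_3$ from every piece not containing it. No tip will lie in more than three pieces. There are three kinds of steps.
\begin{itemize}
\item[(G)] Place single vertices, more than $r_1$ from each other and from $U$. They become tips.
\item[(T)] Given some {\bf roots} in $U$, each listed at most $D$ times, place at each a {\bf tooth}, which is the straightening of a walk with $m$ edges. Put $s_i=\min\{(\kappa i)^{1/10},2r_1\}$. A vertex of time $i\ge1$ must be more than $s_i/2$ from $U$ and from the vertices of time at most $i$ on the other new teeth. The far ends of the teeth become tips.
\item[(L)] Place {\bf links}, which join disjoint pairs of tips. A link must be more than $r_2$ from all tips other than its ends. It must be more than $r_4$ from every piece, old or new, that contains neither of its ends.
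\end{itemize}
Teeth are placed only within {\bf blocks}. A block consists of a bounded number of consecutive steps, in this order: steps (G); a step (T) rooted at the vertices just placed; steps (G) and (L), using only tips of the block; and a step (T) rooted on pieces of the block. Before each step (T), we retire all tips created in the block.

\claim{3} As long as these rules are obeyed, for all $x\in V$, $i\ge1$ and $s\ge0$,
\begin{equation}\label{thin}
P^i(x,\B(U,s))\le(s+1)e^s\left(\exp(-(\kappa i)^{1/8})+\Lambda\rho\right).
\end{equation}

\claimproof{3} By (\ref{near}), we may assume that $s=0$. Since $\max_xP^i(x,U)$ is nonincreasing, we may also assume that $i\le m$. Put $r=\kappa i$, so that $r\le L^{12}$. Call a round {\bf early} if its value of $r_4$ is at least $r^{200}$. The early rounds precede the others.

Consider a ball of radius $R$, where $r\le R\le r^{121}$, and the last early step with a piece meeting it. If this step is of kind (G) or (L), then at most five early pieces meet the ball. Suppose that it is of kind (T), and let $j$ be the largest time of a vertex of its teeth in the ball. If $s_j>4R$, then only one early piece meets the ball. Otherwise $\kappa j\le(4R)^{10}$, and the teeth meeting the ball have their roots in the concentric ball of radius $R^{11}$.

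In this last case, our count is at most $1+D\psi(R^{11})$ times the number of older pieces meeting the larger ball. We repeat the argument for those pieces. Roots lie on pieces of the same block, so the last case occurs at most twice. Hence $\B(x,r)$ contains at most $5(1+D\psi(r^{121}))^2\psi(r)\le\exp(r^{1/50})$ vertices of early pieces.

The other rounds have parameters at most $r^C$. They contain at most $\exp((\log r)^C)$ steps in total. By goodness, each such step contributes at most $\exp((\log r)^C)(\rho+p_i)$ to $P^i(x,U)$. Thus $P^i(x,U)\le2\exp(r^{1/50})p_i+\Lambda\rho$, and (\ref{heat}) proves Claim 3.

\medskip
The next three claims show that the steps can be carried out. In each of them we include the tests of Claim 2 without further mention.

\claim{4} If $\rho\le\sigma\le\Lambda\rho$, then a step (G) can produce a set $Z$ with $1_ZK=(1\pm\epsilon)\sigma\pi$ pointwise. We may require $Z$ to lie in a given side of $H$.

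\claimproof{4} Choose each $v\notin\B(U,r_1)$ independently with probability $\sigma\pi(v)$. If a side is prescribed, use twice this probability on that side only. By reversibility and (\ref{thin}), the mean of $1_ZK$ is $(1\pm\epsilon)\sigma\pi$. Two chosen vertices conflict if they are within distance $r_1$. This contributes at most $4\sigma^2e^{r_1}$ to (\ref{load}).

Apply Lemma~\ref{select} with $\eta=\rho^{3/2}$. Use the tests $(1_ZK)(z)/p_m$ and $(1_{V\setminus Z}K)(z)/p_m$, with $\eta_f=\eta$ and $h_f=\Lambda$. Since $1_VK$ is fixed and bounded, they keep $1_ZK$ within $C\rho^{3/2}$ of its mean. This proves Claim 4.

\medskip
We call $Z$ a {\bf grid of density $\sigma$}. It satisfies $f_S(Z)=\sigma\pi(S)\pm\err(S)$. By including the tests for two consecutive values of $L$, we can make $Z$ a good grid for the next round too. In the last round, $r_1<\kappa$ and $p_1\le\rho^{10}$. There the same argument, with $P$ in place of $K$, lets us require in addition that
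\begin{equation}\label{last}
1_ZP\ge\rho\pi/2,
\end{equation}
if no side is prescribed.

\claim{5} The steps (T) of a block can be carried out, and they preserve the conditions on tips.

\claimproof{5} Run a simple random walk with $m$ edges from each listed root. Condition it to be outside $\B(U,s_i)$ at each time $i\ge1$. By (\ref{thin}), this condition has probability $1-o(1)$.

Two walks conflict if their positions at times $i$ and $i'$ are within distance $s_i$, where $i\ge\max\{1,i'\}$. For roots $x,y$ and given times, (\ref{near}) bounds the probability of this by $Ce^{s_i}\sum_{j\le s_i}P^{i+j+i'}(x,y)$. Summing over $y\in U$ and the times, we find that conflicts contribute at most
$$C\sum_{i=1}^m i(s_i+1)e^{s_i}\left(\exp(-(\kappa i)^{1/8})+\Lambda\rho\right)=o(1)$$
to (\ref{load}). The roots form a good set. Apply Lemma~\ref{select} with $\eta=1$ and straighten the walks. Since $\tau_i\le s_i/4$, rule (T) holds. Since $s_m=2r_1$, the new tips are sufficiently isolated.

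Suppose that a root is more than $r\in\{r_1,r_2\}$ from an old tip. Then its tooth is more than $r^{1/11}$ from that tip. Indeed, vertices with $\kappa i\le r/4$ are within $r/2$ of the root, and the others have $s_i/2>r^{1/11}$. So the first teeth of a block, like its links, are more than $r_2$ from all tips created before the block. The second teeth are therefore more than $r_3$ from them. This proves Claim 5.

\claim{6} (a) Let $A$ and $B$ be disjoint good sets of tips. Suppose that $B$ contains a grid and that
$$f_S(A)+\rho|S|/\Lambda\le f_S(B)+\err(S).$$
Then a step (L) can link every vertex of $A$ to a vertex of $B$.

(b) In the first round, a step (L) can link any given disjoint pairs from a good set of tips.

\claimproof{6} Let $V^\circ=V\setminus\B(U,r_1)$. A $K$-walk is a simple random walk with $m$ or $m+1$ edges, each with probability $1/2$. Let $x$ be a tip or a vertex of $V^\circ$. A $K$-walk from $x$ is {\bf clean} if it ends in $V^\circ$, stays more than $2r_2$ from the tips other than $x$, and stays more than $2r_4$ from the pieces not containing $x$.

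To violate one of the last two conditions, the walk must be in $\B(U,s)$ at a time $i$ with $\kappa i\ge s^{10}$, where $s\in\{2r_2,2r_4\}$. So by (\ref{thin}), it is clean with probability at least $1-\epsilon$. Let $K^\circ(x,z)$ be the probability that it is clean and ends at $z$. We also have
\begin{equation}\label{clean}
1_BK^\circ\ge1_BK-\epsilon\rho\quad\text{on }V^\circ.
\end{equation}
Indeed, the walks with $k\in\{m,m+1\}$ edges from $B$ to $z\in V^\circ$ that have a violation at time $i$ have total weight at most
$$C\max_uP^i(u,U)\cdot P^{k-i}(z,\B(U,s)).$$
If $i\le m/2$, this is at most $(\exp(-s^{5/4})+\Lambda\rho)\cdot\Lambda e^{2s}\rho\le\epsilon\rho$. If $i>m/2$, it is at most $\Lambda\rho\cdot\epsilon$, because $z\in V^\circ$.

For (a), choose $\xi=1/\Lambda$ small enough and $\Lambda_1=\Lambda$ large enough in terms of the hypotheses. Form a network on $V^\circ$ as follows. Each $a\in A$ supplies one unit, distributed as the end of a $K$-walk from $a$ conditioned to be clean. The vertex $z$ can absorb $(1-\xi)(1_BK^\circ)(z)$. The arc $zz'$ has capacity $\Lambda_1\rho\,\pi(z)K^\circ(z,z')$.

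For $|x|\le1$ we have $1-x^m(1+x)/2\ge(1-x)/2$. Applied to the eigenvalues of $P$, this gives $\sum_{z\in S}\pi(z)K(z,\overline S)\ge\partial S/2$. So the capacity leaving $S\subseteq V^\circ$ is at least $\Lambda_1\rho(\partial S/2-\epsilon|S|)$. By the hypothesis, (\ref{clean}) and the max-flow min-cut theorem, the whole supply can be absorbed.

Choose such a flow with the least total value on the arcs. Then every vertex with positive outflow absorbs its full capacity. This capacity is at least $c\rho$, since $B$ contains a grid, while the outflow is at most $\Lambda_1\rho$.

Define a random {\bf route} from $a\in A$. Start with a clean $K$-walk from $a$. At each vertex reached, stop or take an arc with probabilities proportional to the flow, and realize each arc by a random clean $K$-walk with the given ends. On stopping at $z$, choose a clean $K$-walk from $B$ to $z$ in proportion to its weight, and follow it backwards.

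The route stops with probability at least $c/\Lambda_1$ at each vertex reached. Condition it to have at most $L\Lambda_1$ legs, which has probability at least $1-\epsilon$. With one route from each $a\in A$, the expected number ending at any $b\in B$ is at most $1-\xi/2$. The hypothesis of Claim 2 holds with $\nu=\Lambda(1_A+1_B+\rho\pi)$.

Now take $N$ independent routes from each $a\in A$, where $N\le\Lambda$ is chosen below. Two routes conflict if they have no common end and come within distance $3r_4$. Fix a route and a vertex $u$ within $3r_4$ of it. If $u$ is within $r_2$ of a tip, then that tip is an end of this route and of every route through $u$, so $u$ causes no conflict. Otherwise, by (\ref{thin}), the expected number of routes through $u$ is at most $\Lambda(\exp(-r_2^{1/8})+\rho)$. There are at most $\Lambda e^{3r_4}$ choices of $u$. So conflicts contribute at most $\epsilon$ to (\ref{load}).

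Apply Lemma~\ref{select} with $\eta=\xi/20$, testing the number of routes ending at each $b\in B$ with $\eta_f=\eta$. We may take $h_f=\Lambda$ independently of $N$. For a suitable $N\le\Lambda$, at most $N$ routes end at each $b$. By Hall's theorem, we can keep one route from each $a$ so that their ends are distinct. Straightening moves them by at most $(\log L)^C$, and gives the links.

For (b), we have $m\ge\log^8n$. By (\ref{mix}), the clean $K$-walks from the two tips of a pair can be coupled to end at the same vertex with probability $1-o(1)$. Condition on this to get one route for each pair. The same bound on conflicts applies. This proves Claim 6.

\medskip
Let $q=\lceil\exp((\log L)^{C_0})\rceil$, where $C_0$ is a large constant, and let $\zeta=2q\rho$. Given a router $(W,T)$ with $W\subseteq U$, a {\bf lead} of a tip $z$ is a connected union of pieces that includes all pieces through $z$ and meets $W$ in exactly one vertex, which is a terminal. We say that the router is {\bf ready} if there are two disjoint grids $Z_1,Z_2$ of density $\zeta$ whose vertices are tips with pairwise disjoint leads.

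\claim{7} There is a ready router for the first value of $L$.

\claimproof{7} We use a chain of switches, as in~\cite{BMMP26}, and build the switches from even cycles, as in~\cite{HMMP23,Muye26}. Place a grid of density $2\zeta$, place two teeth at each of its vertices, and link their two tips. This yields disjoint even cycles, one through each vertex of the grid. Place a tooth at every vertex of these cycles. By Claim 6(b), we can now join any chosen disjoint pairs of cycle vertices by disjoint paths outside the cycles.

Label a cycle by the integers modulo $2l$, and join $i$ to $-i$ for $2\le i\le l-1$. Each of the two perfect matchings of the cycle then covers this {\bf switch} by two paths. Their ends are $\{0,1\}$ and $\{-1,l\}$ in the first state, and $\{0,-1\}$ and $\{1,l\}$ in the second.

Order the switches, and join vertex $l$ of each to vertex $0$ of the next. The unused ends are the terminals. Given a matching on them, put all switches in the first state, which gives a $2$-factor. Then go through the switches, changing the state whenever the two paths lie on different cycles. Each change merges two cycles, and at the end there is only one. So we have a router.

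It has $(4+o(1))\zeta\pi(V)$ terminals. Place $Z_1$ and $Z_2$, and link their vertices to the teeth of distinct terminals. This proves Claim 7.

\claim{8} A router that is ready for $L$ can be extended to one that is ready for $L-c_0$.

\claimproof{8} We first construct $q$ disjoint graphs $H_1,\dots,H_q$, using one block for each.

\smallskip\noindent{\it Constructing $H_h$.}
Place grids $X$ and $Y$ of density $\rho$ in opposite sides of $H$, and place $D$ teeth at each of their vertices. Place a grid $Z$ of density $1.1D\rho$. By tameness and Claim 6(a), we can link the tips of the teeth at $X$ into $Z$, and then do the same for $Y$.

Define a bipartite multigraph $\Gamma$ on $X\cup Y$, with one edge for each vertex of $Z$ used twice. Its maximum degree is at most $D$. Realize each edge by a path inside its two teeth and two links. These paths are internally disjoint, and each has an odd number of edges, at least three.

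Each of these paths has at most $\ell=\exp((\log L)^C)$ vertices, where $C$ does not depend on $C_0$. Indeed, $\Lambda_1$ in Claim 6 depends here only on estimates for the steps of this block. Earlier steps enter only through (\ref{thin}), which affects only the terms $\epsilon$ and $o(1)$. We fix $C_0$ so that $q\ge(\ell L)^2$.

Take a maximal family of vertex-disjoint subgraphs of $\Gamma$ as in Lemma~\ref{shatter}. Let $N$ be their union, and let $A$ be the union of their shattered sets. Let $X_A$ be the set of ends of $A$ in $X$. We show that, for an absolute constant $c_2>0$,
\begin{equation}\label{gain}
c_2\rho\,\pi(S)-\err(S)\le f_S(X_A)\le\rho\,\pi(S)+\err(S).
\end{equation}
The upper bound holds since $X_A\subseteq X$. For the lower bound, give an edge $xy$ the weight $\min\{f_S(x),f_S(y)\}$. By tameness and inclusion--exclusion in $Z$, the total weight is at least $0.9D\rho\,\pi(S)-\err(S)$.

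Let $O=V(\Gamma)\setminus V(N)$. By maximality, every $O'\subseteq O$ spans at most $D|O'|/4$ edges. Applying this to the level sets of $f_S$, we see that the edges inside $O$ have weight at most $Df_S(O)/4\le0.5D\rho\,\pi(S)+\err(S)$. Hence $f_S(V(N))\ge0.4\rho\,\pi(S)-\err(S)$. Every vertex of $N$ is a bounded number of edges of $\Gamma$ away from $X_A$. So tameness gives (\ref{gain}).

Let $H_h$ be the subdivision of $N$ in $H$. Its perfect matchings correspond to those of $N$. For each $e\in A$, choose one end of its path, and let $a,o,a'$ be the first three vertices from that end. Call $\{a,a'\}$ a {\bf couple} of {\bf inputs}, and call $o$ its {\bf output}. These triples are disjoint. A perfect matching of $H_h$ matches $o$ to $a$ if it uses $e$, and to $a'$ otherwise. Since $A$ is shattered, we can prescribe these choices independently for all couples.

Call the other vertices of $H_h$ {\bf entries} if they lie in the side of $X$, and {\bf exits} otherwise. We choose the ends above so that
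\begin{equation}\label{balance}
|f_S(\text{entries})-f_S(\text{exits})|\le\err(S).
\end{equation}
To do so, choose each end uniformly at random, which splits $X_A$ into sets $X'$ and $X''$. Apply Lemma~\ref{select} with $\eta=\eta_f=\rho$ to the tests $(1_{X'}K)(z)/p_m$ and $(1_{X''}K)(z)/p_m$. We get $|f_S(X')-f_S(X'')|\le\epsilon\rho|S|$. A perfect matching of $H_h$ pairs its two sides. Each triple has one extra vertex in the side of its chosen end. So (\ref{balance}) follows from tameness.

Finally, place a tooth at every vertex of $H_h$. From now on, linking a vertex of $H_h$ means linking the tip of its tooth.

\smallskip\noindent{\it Joining exits to later entries.}
Place grids $R_0,\dots,R_q$, where $R_h$ has density $(1+h/q)\sqrt q\,\rho$. For $h=1,\dots,q$, do the following.
\begin{itemize}
\item Link the entries of $H_h$ into $R_{h-1}$. This is possible since $f_S(V(H_h))\le2D\ell\rho\,\pi(S)+\err(S)$.
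\item Take the exits of $H_h$ together with the vertices of $R_{h-1}$ not just used, and link them into $R_h$. This is possible since, by (\ref{balance}), the value of $f_S$ on this set is $f_S(R_{h-1})\pm\err(S)$.
\end{itemize}
Call a vertex of $R_0\cup\dots\cup R_q$ {\bf loose} if it is an end of exactly one link. For $0<h<q$, the loose vertices of $R_h$ have $f_S$-value at most $q^{-1/2}\rho\,\pi(S)+\err(S)$. So all the loose vertices together have $f_S$-value at most $4\sqrt q\,\rho\,\pi(S)+\err(S)$. By (\ref{gain}) and Claim 6(a), we can link all loose vertices and all outputs into $Z_1$.

These links, with the teeth and leads that they reach, form disjoint connected chains. Choose a path between the two ends of each chain. Every entry, exit and output is an end of exactly one of these {\bf connecting paths}. The path of an output ends at an old terminal. A connecting path with no end at an old terminal joins an exit of some $H_h$ to an entry of some $H_{h'}$ with $h'>h$.

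\smallskip\noindent{\it The new router.}
Let $W'$ consist of $W$, the graphs $H_h$ and the connecting paths. Let $T'$ consist of all inputs and the old terminals that are not ends of connecting paths. Counting the ends of these paths shows that $|T'|$ is even.

Let $M$ be a perfect matching on $T'$. The union of $M$ with the couples is bipartite. So, as in the routing of Bene\v s networks~\cite{Bene65}, we can colour $T'$ red and blue so that every edge of $M$ and every couple has exactly one red vertex. In each $H_h$, take a perfect matching that matches every output to its red input.

Consider the union of these matchings, $M$ and the connecting paths. The old terminals have degree one in it, and all its other vertices have degree two. The red end of an edge of $M$ either is an old terminal or leads through an output to an old terminal. Thus no cycle contains an edge of $M$, an input or an output. Any other cycle would pass from an entry to an exit of the same $H_h$, then to an entry with a larger index, and so on. This is impossible.

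So the union consists of paths that pair up $T$. The old router completes them to a Hamilton cycle on $W'$. Hence $(W',T')$ is a router.

\smallskip\noindent{\it The new grids.}
Let $B$ consist of $Z_2$, the unused vertices of $Z_1$ and the tips of the teeth at the inputs. These tips have disjoint leads. Each couple has two inputs and one output, so (\ref{gain}) gives
$$f_S(B)\ge\left(2\zeta+c_2q\rho-4\sqrt q\,\rho\right)\pi(S)-\err(S)\ge(2+c_2/3)\,\zeta\,\pi(S)-\err(S).$$
The density required for the next round is at most $e^{c_0}\zeta$. Take $c_0$ small in terms of $c_2$. Place two grids of that density, valid for both rounds, and link them into $B$. Retire all other tips.

Every estimate of this round was obtained from grids through a bounded number of steps, followed by a sum over $h$. The estimates for a new grid involve the past only through (\ref{thin}). So the exponents in $\Lambda$ and $\epsilon$ do not deteriorate from round to round. This proves Claim 8.

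\medskip
In the last round, choose the new grids so that (\ref{last}) holds, and extend the terminals along the leads to these grids. Every vertex of $H$ then has at least $c\rho d=d^{1-o(1)}$ neighbours among the terminals. The router lies in $U$, and $P(v,U)=o(1)$ for all $v$ by (\ref{thin}). This proves Theorem~\ref{router}.
\end{proof}

\subsection{The Hamilton cycle}
It remains to connect a family of routers and to cover the other vertices. We use two known results.

\begin{theorem}[Enomoto, Jackson, Katerinis and Saito~\cite{EJKS85}]\label{factor}
If $k$ is even, then every $k$-tough graph with more than $k$ vertices has a $k$-regular spanning subgraph.
\end{theorem}

The second is \cite[Theorem 4.5]{AhBe06}, combined with the domination bound on the connectivity of an independence complex (see~\cite{Mesh03}).

\begin{theorem}[Aharoni and Berger~\cite{AhBe06}]\label{base}
Let a matroid and a graph have the same ground set. Suppose that for every flat of corank $p\ge1$ and every set $X$ of at most $2p$ elements, some element outside the flat is neither in $X$ nor adjacent to $X$. Then some base of the matroid is independent in the graph.
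\end{theorem}

Let $J$ be a graph with maximum degree at most $\Delta$. We consider objects that each {\bf occupy} between one and four vertices of $J$. Call them {\bf scattered} if the occupied sets are at pairwise distances greater than two in $J$.

\begin{lemma}\label{trees}
Let $\Omega_1,\dots,\Omega_b$ be multigraphs on a common node set, whose edges are such objects. Suppose that for every $i$ and every partition of the nodes into $p\ge2$ parts, no set of at most $8b(\Delta+1)^2(p-1)$ vertices of $J$ meets all edges of $\Omega_i$ between different parts. Then there are spanning trees of $\Omega_1,\dots,\Omega_b$ whose edges, taken together, are scattered.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{base} to the direct sum of the graphic matroids, with two elements adjacent if they are not scattered. A flat of corank $p'$ gives, for some $i$, a partition with $p-1\ge p'/b$ whose crossing edges lie outside the flat. At most $8p'(\Delta+1)^2$ vertices are within distance two of $2p'$ given objects.
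\end{proof}

For $Z\subseteq V(G)$ and an integer $t$, call the pair $(G,Z)$ {\bf $t$-tough} if $|Z|>t$ and, for every $X$, at most $\max\{1,|X|/t\}$ components of $G-X$ meet $Z$. In this case $|N(I)|\ge t|I|$ for every independent set $I\subseteq Z$. The next lemma shows that only a sparse set outside $Z$ is needed to keep the pair tough.

\begin{lemma}\label{keep}
For all $k,\Delta$ there is $t$ with the following property. Let $(G,Z)$ be $t$-tough. Let $J$ be a spanning subgraph of $G$ with maximum degree at most $\Delta$, in which every vertex has a neighbour in $Z$. Then there is $Z'\subseteq V(G)\setminus Z$, with at most three vertices in each $J$-neighbourhood, such that $(G[Z\cup Z'],Z)$ is $k$-tough.

Moreover, let a multigraph $\Omega$ be the union of eight edge-disjoint spanning trees. Suppose that its edges have pairwise disjoint labels, each a vertex or an edge of $J-Z$. Then $Z'$ can be chosen to avoid the labels of some spanning tree of $\Omega$.
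\end{lemma}
\begin{proof}
We use the following consequence of matroid intersection. Suppose that a multigraph is the union of $ab$ edge-disjoint spanning trees, and that in some matroid on its edges every set $S$ has rank at least $|S|/a$. Then some independent set is the union of $b$ edge-disjoint spanning trees. Indeed, deleting $S$ lowers the rank of the $b$-fold union of the graphic matroid by at most $|S|/a$.

Choose $s$ large in terms of $k$ and $\Delta$, and $t$ large in terms of $s$. Take a maximal family of disjoint subsets of $Z$ that have at least $s$ vertices and induce $s$-tough graphs. Call them {\bf cores}, and let $B$ be the rest of $Z$.

Every nonempty $B'\subseteq B$ with independence number $a$ satisfies $|B'|\le s(3a-2)$. This is clear if $|B'|<s$. Otherwise, deleting fewer than $sj$ vertices from $G[B']$ leaves $j\ge2$ components, and we apply induction to them. Consequently $|N(B')|\ge t|B'|/(3s)$.

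Put $\bar v=v$ for $v\in Z$. For other $v$, let $\bar v$ be a $J$-neighbour of $v$ in $Z$. An {\bf arc} from $b\in B$ is a walk $b\,v\,\bar v$ with $v\in N(b)$. It occupies $\{v,\bar v\}$. Apply Theorem~\ref{base} to the partition matroid with $10k+2$ classes for each $b$, each class being a copy of the set of arcs from $b$. By the bound on $|N(B')|$, we obtain $10k+2$ arcs from each $b$, all scattered.

Each label meets at most one arc, and each arc meets at most one label. Apply the matroid fact, with $a=2$, to the partition matroid that allows $5k+1$ arcs from each vertex of $B$ to be met. We obtain four edge-disjoint spanning trees of $\Omega$. Discard the arcs meeting their labels.

The arcs have distinct last vertices, so each vertex of $B$ lies on at most one directed cycle of arcs. Discard the arcs on such cycles. We can still keep $5k$ arcs from each vertex of $B$, and we give them the colours $1,\dots,5k$. Starting from $\bar v$ and following arcs of colour $i$, we reach a core $Q_i(v)$.

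For each edge $uv$ of $G$, define a {\bf bridge} of colour $i$. It is the walk $\bar u\,u\,v\,\bar v$, it occupies these vertices, and we regard it as an edge between $Q_i(u)$ and $Q_i(v)$. Suppose that $X$ meets all bridges of colour $i$ that cross a partition of the cores into $p\ge2$ parts, and that $|X|\le80k(\Delta+1)^2(p-1)$. Fewer than $(p-1)/2$ parts lie inside $X$, since $s$ is large. So at least $\max\{2,p/2\}$ components of $G-X$ meet $Z$, a contradiction. By Lemma~\ref{trees}, we can choose two spanning trees of bridges in each colour, all scattered.

Each label meets at most one chosen bridge, and each bridge meets at most two labels. Call a set of labels independent if no two meet the same bridge, and the bridges that they miss still connect the cores in every colour. This is a cographic matroid with some elements deleted, doubled or added freely. Every set $S$ has rank at least $|S|/4$ in it. By the matroid fact, our four trees contain a spanning tree with independent labels. Discard the bridges meeting these labels.

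Let $Z'$ be the set of vertices outside $Z$ on the remaining arcs and bridges. Scattering gives the bound of three. It remains to check toughness.

Let $X\subseteq Z\cup Z'$. Each vertex is occupied by at most one arc and one bridge. So in some colour, at most $2|X|/(5k)$ arcs and bridges occupy a vertex of $X$. The arcs and bridges of this colour form a connected graph whose nodes are the cores and the vertices of $B$. Delete those that occupy a vertex of $X$. Each vertex of $X\cap B$ now has degree at most one, so deleting it creates no further component. Deleting $X$ from the cores creates at most $|X|/s$ further components.

Thus at most $1+2|X|/(5k)+|X|/s$ components of $G[Z\cup Z']-X$ meet $Z$. If this number of components is at least two, it is at most $|X|/k$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[\bf Proof of Theorem~\ref{main}]
Let $\alpha=10^{-4}$, and let $d$ be a large even constant. Put $k=2\lfloor d^{0.01}\rfloor$ and $\delta=d^{-0.001}$. Choose integers $t_2,t_1,t_0$ in this order, each sufficiently large. Let $G$ be $t_0$-tough. We may assume that $G$ is not complete, so it has more than $t_0$ vertices. By Theorem~\ref{factor}, it has a $d$-regular spanning subgraph $F$ and a $k$-regular spanning subgraph $F'$. Let $P$ now denote the simple random walk on $F$.

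\claim{9} There are disjoint sets $Y,Y',T_1,Z_0$ with the following properties.
\begin{itemize}
\item In both $F$ and $F'$, the proportions of each neighbourhood lying in these sets are $1+o(1)$ times $\alpha$, $\alpha$, $\delta$ and $1-2\alpha-\delta$, respectively.
\item There is an induced subgraph $G_1$, disjoint from $Y\cup Y'\cup T_1$, such that $(G_1,Z_0)$ is $t_1$-tough.
\item For all $u,w:V(G)\to[0,1]$,
\begin{equation}\label{alike}
\Big|\sum_{x\in Y}Pu(x)Pw(x)-\sum_{x\in Y'}Pu(x)Pw(x)\Big|\le o(1)\,(\|u\|_1+\|w\|_1).
\end{equation}
\end{itemize}

\claimproof{9} Assign the vertices independently to four classes with the stated probabilities. Apply Lemma~\ref{select} with $\eta=\eta_f=d^{-0.002}$. Test the number of neighbours of each vertex in each class, with $h_f=C\log d$. For each class, also include the tests of Lemma~\ref{allsets} with $K=P$, $\beta=d^{-1/3}$, $N=d^2$, $\eta'=\eta$ and $\phi(a,b)=ab$. Here $\theta_x$ is the unit mass at $(x,x)$ if $x$ is in the class, and zero otherwise.

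The sums over all four classes are fixed, so the upper bounds also give lower bounds. This proves the first property, and it proves (\ref{alike}) for indicator functions. The general case follows by integrating over level sets.

Apply Lemma~\ref{keep} to $(G,Z_0)$ with $J=F\cup F'$, and let $G_1=G[Z_0\cup Z']$. Remove $Z'$ from $Y$, $Y'$ and $T_1$. This removes at most three vertices from each neighbourhood, so the other two properties persist. This proves Claim 9.

\claim{10} There are disjoint routers in $Y\cup Y'\cup T_1$, each with at least $\sqrt d$ terminals, such that every vertex of $T_1$ is a terminal.

\claimproof{10} Here all edges are edges of $F$. Apply Theorem~\ref{router} repeatedly to find vertex-disjoint graphs $H$ in $F[Y]$, until the rest $O$ of $Y$ has no subgraph of average degree at least $\alpha d/2$. Let $Q$ be the set of vertices of these graphs outside their routers, and let $R=Y\setminus Q$. If $R'\subseteq R$ has $a$ vertices in routers and $b$ vertices in $O$, then
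\begin{equation}\label{leave}
e(R',Y\setminus R')\ge\max\{cda,\ \alpha db/3-da\}\ge c_3d|R'|,
\end{equation}
where $c_3>0$ is a constant.

We show that, for a small constant $\gamma>0$, every $S\subseteq Y'$ satisfies
\begin{equation}\label{escape}
e(S,Y'\setminus S)+e(S,Q)\ge\gamma d|S|.
\end{equation}
Suppose not. Put $f=\alpha^{-1}P1_S$ and $\langle u,w\rangle=\alpha^{-1}\sum_xu(x)Pw(x)$. Then $f\le1+o(1)$ and $\|f1_Y\|_1\le(1+o(1))|S|$. Both $\|1_S-f1_{Y'}\|_1$ and $\|f1_Q\|_1$ are at most $C\gamma|S|$. Hence $\langle f1_{Y'},f1_{Y'}\rangle\ge(1-C\gamma)|S|$.

Using (\ref{alike}) twice, we replace $Y'$ by $Y$ in both arguments. Removing $Q$, we get $\langle f1_R,f1_R\rangle\ge(1-C\gamma)|S|$. On the other hand, $f(x)f(y)\le(1+o(1))\min\{f(x),f(y)\}$. So (\ref{leave}), applied to the level sets of $f1_R$, gives $\langle f1_R,f1_R\rangle\le(1-c_3)|S|$. This contradiction proves (\ref{escape}).

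Let each vertex of $T_1$ send one unit of flow evenly to its neighbours in $Y'$. Each vertex of $Y'$ receives at most $C\delta$. By (\ref{escape}), this can be sent on through $Y'$ into $Q$ with at most $C\delta/d$ on each edge. Let each vertex of $Q$ pass what it receives evenly to the terminals adjacent to it in its graph $H$. Every vertex outside $T_1$ carries at most $\delta d^{o(1)}<1$.

By integrality of flows, there are disjoint paths from the vertices of $T_1$ to terminals, otherwise avoiding the routers. Extend the routers along these paths. This proves Claim 10.

\claim{11} There are disjoint paths between terminals, otherwise avoiding the routers, that join the routers in a spanning tree and have the following properties. Let $T$ be the set of unused terminals, and let $V'$ be the set of vertices outside the routers and these paths. There is a $t_2$-tough pair $(G_2,Z)$, where $G_2$ is an induced subgraph of $G[V']$. Every vertex has at least $(1-3\alpha)k$ $F'$-neighbours in $Z$ and at least $\delta k/2$ in $T$.

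\claimproof{11} An {\bf option} is a path between terminals of different routers that has one or two internal vertices, all in $G_1$, and whose first and last edges are in $F'$. It occupies its vertices. We apply Lemma~\ref{trees} with $J=F'$ to eight copies of the multigraph of options.

Suppose that a set $X$ of at most $Ck^2(p-1)$ vertices meets all options crossing a partition of the routers into $p\ge2$ parts. Let $X^+$ consist of $X$ and its $F'$-neighbours. Each vertex of $G_1-X^+$ is $F'$-adjacent to some terminals. They all belong to one part, and this part is the same for adjacent vertices of $G_1-X^+$.

Every terminal has an $F'$-neighbour in $Z_0$. So at most $k|X^+|/\sqrt d<(p-1)/2$ parts have no terminal with an $F'$-neighbour in $Z_0\setminus X^+$. Thus at least $\max\{2,p/2\}$ components of $G_1-X^+$ meet $Z_0$, contrary to the choice of $t_1$.

We therefore have eight spanning trees of options, all scattered in $F'$. Let $Z$ be $Z_0$ without their vertices. Each $F'$-neighbourhood meets at most one of these options, so the degree conditions hold. Label each option by its interior. Apply Lemma~\ref{keep} to $(G_1,Z)$, where $J$ consists of $F'[V(G_1)]$ and the edges used as labels. It gives $G_2$ and a spanning tree of options avoiding $G_2$. This proves Claim 11.

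\medskip
Let $q=\lceil\delta^{-2}\rceil$ for the rest of the proof.

\claim{12} There is a partition of $V'$ into layers $V_1,\dots,V_q$ such that, with $V_0=T$, the following hold. Here a neighbour of a vertex is {\bf lower} or {\bf higher} according to the index of its layer.
\begin{itemize}
\item[(i)] Every $I\subseteq V'$ has at least $(1+\frac1{4q})|I|$ lower neighbours.
\item[(ii)] Every $I\subseteq(T\cup V')\setminus Z$ has at least $|I|$ higher neighbours.
\end{itemize}

\claimproof{12} Put $k'=\lfloor k/4\rfloor$. For $O\subseteq V'$, let $A$ be the set of vertices of degree less than $k'$ in $G[V'\setminus O]$. We first show that $|A|\le|O|$.

Every vertex of $A$ has at least $k/2$ $F'$-neighbours in $O$. Every vertex has at most $3\alpha k$ $F'$-neighbours outside $Z$. So $|A\setminus Z|\le6\alpha|O|$. The set $A\cap Z$ contains an independent set $I$ with $|I|\ge|A\cap Z|/k'$, and $t_2|I|\le|N_{G_2}(I)|\le|O|+k'|I|$. So $|A\cap Z|\le|O|/2$, and $|A|\le|O|$ follows.

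Given $I,I'\subseteq V'$, take $O=V'\setminus(I\cup I')$. The number of adjacent ordered pairs in $I\times I'$ is at least the sum of the degrees in $G[V'\setminus O]$ of the vertices of $I\cap I'$. It is therefore at least
$$k'(|I\cap I'|-|O|)=k'(|I|+|I'|-|V'|).$$
This is the cut condition for a $k'$-factor in the bipartite double cover of $G[V']$. So there is a digraph on $V'$, using only edges of $G$, with all in-degrees and out-degrees equal to $k'$.

Put each vertex of $V'$ in $V_i$ with probability $w_i$ proportional to $2q-i$. Then $\frac2{3q}\le w_i\le\frac4{3q}$ and $w_i/w_{i+1}\ge1+\frac1{2q}$. Since $k/q^3$ is at least a positive power of $d$, the Chernoff bound and the local lemma give an outcome in which every vertex has, for each $i$,
\begin{itemize}
\item $(1\pm\frac1{20q})w_ik'$ in-neighbours and out-neighbours in $V_i$, if it belongs to $V'$;
\item at least $k/(2q)$ $F'$-neighbours in $V_i\cap Z$, at most $2k/q$ in $V_i$, and at most $k/(100q)$ in $V_i\setminus Z$.
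\end{itemize}
Now move the vertices of $V_q\setminus Z$ to $V_1$.

Counting arcs from $V_i$ to $V_{i+1}$ proves (i) for subsets of $V_{i+1}$, using only neighbours in $V_i$. Counting $F'$-edges does the same for $V_1$ and $T$, since $\delta k/2\ge2\cdot4k/q$. Adding these bounds gives (i).

For (ii), let each vertex of $V_i\setminus Z$, where $1\le i<q$, spread one unit evenly over its $F'$-neighbours in $V_{i+1}\cap Z$. Let each vertex of $T$ spread one unit evenly over its $F'$-neighbours in $Z$. No vertex receives more than $1/25+4\alpha<1$. This proves Claim 12.

\claim{13} The set $T\cup V'$ can be partitioned into paths whose ends are exactly the vertices of $T$, each path having two distinct ends.

\claimproof{13} Form a graph with a vertex $v^+$ for each $v\in T\cup V'$ and a vertex $v^-$ for each $v\in V'$. For every edge $uv$ of $G[T\cup V']$, include $u^+v^+$. If $u$ is lower than $v$, also include $u^+v^-$. This graph has even order, since $|T|$ is even. We check Tutte's condition.

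Delete a set $X^+$ of plus vertices and a set $X^-$ of minus vertices. By Claim 11, at most $1+|X^+|/t_2$ components contain a vertex $z^+$ with $z\in Z$. Every other odd component has an excess of one sign.

Apply (ii) to the plus vertices of the components with an excess of plus vertices. It shows that there are at most $|X^-|$ such components. Similarly, (i) shows that at most $|X^+|/(1+\frac1{4q})$ components have an excess of minus vertices. Since $t_2\ge4q+1$, there are at most $|X^+|+|X^-|+1$ odd components. By parity, there are at most $|X^+|+|X^-|$. So there is a perfect matching.

Its edges $u^+v^-$ give each vertex of $V'$ a lower predecessor. They therefore partition $T\cup V'$ into ascending paths, possibly trivial, that start in $T$. Its edges $u^+v^+$ pair up the last vertices of these paths. This proves Claim 13.

\medskip
Regard the routers as nodes, and the paths of Claims 11 and 13 as edges. This multigraph is connected. Its degrees are even, since every terminal is used exactly once. Take an Euler tour, and replace each passage through a router by a new edge between the two terminals concerned. We obtain a single cycle through all terminals and all vertices outside the routers.

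Now treat the routers one at a time. Deleting the new edges of a router cuts the current cycle into paths that pair up its terminals. By the definition of a router, these paths can be joined into a single cycle that uses all its vertices and, inside it, only edges of $G$. After the last router, we have a Hamilton cycle of $G$.
\end{proof}

\end{document}
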